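\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{estimate}[thm]{Estimate}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\m}{\mathsf m}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Maximal Fourier sums over lacunary polygons]{$L^p$ estimates for maximal Fourier sums over lacunary polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carleson's theorem holds in the plane when partial sums are taken over the dilates of a polygon, and it is open for the disc. We prove it, in $L^p$ for all $1<p<\infty$, for convex bodies with infinitely many sides that are circumscribed about the disc along a lacunary set of finite order. To our knowledge no planar convex body other than a polygon was known to have this property, even for $p=2$. In outline, the proof resembles a strategy which Bateman and Thiele devised for the Hilbert transform along one-variable vector fields.
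\end{abstract}

\maketitle

\section{Introduction}

For an angle $\theta$ write $e_\theta=(\sin\theta,\cos\theta)$. To a closed set $\Theta$ of angles, all of whose gaps are shorter than $\pi$, we associate the convex body
$$K_\Theta=\{\zeta\in\R^2:\ \zeta\cdot e_\theta\le 1\text{ for all }\theta\in\Theta\}$$
and the partial Fourier integrals
$$S^\Theta_Rf(z)=\int_{RK_\Theta}\widehat f(\zeta)e^{2\pi i z\cdot\zeta}\,d\zeta .$$
Following \cite{SS}, we call a closed subset $\Theta$ of the circle or of the line \emph{lacunary} if there are $0<\lambda\le1$ and closed sets $\Theta_0\subset\dots\subset\Theta_D=\Theta$, with $\Theta_0$ finite, such that
\begin{equation}\label{lac}
|\theta-\theta'|\ge\lambda\dist(\theta,\Theta_{i-1})\quad\text{for all distinct }\theta,\theta'\in\Theta_i,\quad 1\le i\le D.
\end{equation}
Our main result is:

\begin{thm}\label{main}
Suppose $\Theta$ is lacunary and $1<p<\infty$. Then
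$$\big\|\sup_{R>0}|S_R^\Theta f|\big\|_p\lesssim\|f\|_p .$$
\end{thm}

Here $f$ is a Schwartz function. Transference \cite{KT} gives the same inequality on the torus. Hence for every $f\in L^p(\mathbb T^2)$ with $p>1$,
$$\lim_{R\to\infty}\sum_{n\in RK_\Theta\cap\mathbb Z^2}\widehat f(n)e^{2\pi i n\cdot z}=f(z)\quad\text{for almost every }z.$$

If $\Theta$ is finite, then $K_\Theta$ is a polygon. On the sector over each side, $S_R^\Theta$ is a one dimensional partial Fourier integral in the direction normal to that side, and the theorem follows by adding up finitely many Carleson operators. The first new case is the set of angles $2^{-k}$, $k\geq 0$, together with $0$ and finitely many further angles. Here the sectors are still orthogonal, but the supremum stands outside an infinite sum.

\subsection{Remarks and related work}

The theorem of Carleson \cite{Ca} and Hunt \cite{H} was extended to squares and polygons by Tevzadze \cite{T}, Sj\"olin \cite{Sj} and C.~Fefferman \cite{F1}. A variational form for polytopes is in \cite{Da}. At the other extreme, $K_\Theta$ is the disc when $\Theta$ is the whole circle. Convergence is then known in $L^2$ along lacunary radii \cite{CRV}, and is open for unrestricted radii. Our constants grow with $D$, and we do not settle that problem.

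For a fixed radius, $L^p$ bounds for lacunary polygons go back to C\'ordoba and R.~Fefferman \cite{CF} and to Nagel, Stein and Wainger \cite{NSW}. Some hypothesis on $\Theta$ is needed when $p\ne2$, because the disc is not an $L^p$ multiplier \cite{F2}. The obstruction comes from Kakeya sets, whose relation to lacunarity is studied in \cite{B,HRS}. Lacunarity alone does not make a maximal operator bounded: Karagulyan \cite{K} showed that the maximal Hilbert transform over any infinite set of directions is unbounded on $L^2$.

In outline, our proof resembles that of Bateman and Thiele \cite{BT}. They split their operator into frequency pieces which can be estimated in $L^2$ one at a time. They then recombine the pieces by discarding exceptional sets that are built by covering lemmas and are common to all pieces, and conclude by restricted weak type interpolation. Demeter and Silva \cite{DS} applied this principle to the operators of \cite{CF}. We use sectors in place of the strips of \cite{BT}, and common exceptional sets that also take care of the supremum.

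The new ingredient is geometric. The contribution of a side varies slowly along the normal to that side, and different sides have different normals. It is therefore rare for two sides to oscillate at the same point over a range of radii in which the \emph{average} oscillation is small. Singling out one dominant piece in this way resembles the argument of Bourgain and Guth \cite{BG}. Chaining by means of variation norms is due to Bourgain \cite{Bo}, and our covering lemma is a variant of the mass lemma of Lacey and Thiele \cite{LT}.

We rely on two known theorems. For $g$ on the line let $T_Rg$ have Fourier transform $\one_{(-\infty,R]}\widehat g$. Let $\Var$ denote the $3$-variation in $R$, the supremum of $(\sum_j|a_{R_{j+1}}-a_{R_j}|^3)^{1/3}$ over increasing sequences $(R_j)$.

\begin{thm}\label{carleson}
{\rm(a) (\cite{OSTTW})} We have $\|\Var T_Rg\|_2\lesssim\|g\|_2$.

{\rm(b) (\cite{HY}, \cite[Chapter 6]{G})} For $1<p<\infty$ and $w\in A_p$, the operator $\sup_R|T_Rg|$ is bounded on $L^p(w)$, with a bound depending only on $p$ and the $A_p$ constant of $w$.
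\end{thm}

Let $M_\theta$ be the Hardy--Littlewood maximal operator in the direction $e_\theta$.

\begin{thm}[\cite{SS}]\label{LP}
Let $E$ be lacunary and $1<p<\infty$. If $E\subset\R$, the projections $\Pi_\omega$ onto the frequency intervals complementary to $E$ satisfy $\|(\sum_\omega|\Pi_\omega g|^2)^{1/2}\|_p\sim\|g\|_p$. If $E$ is a set of angles, the same holds in the plane for the complementary sectors, and $\sup_{\theta\in E}M_\theta$ is bounded on $L^p$. The constants depend only on $p$, $D$, $\lambda$ and the size of the initial finite set.
\end{thm}

The \emph{Whitney intervals} of $E$ are the components of the sets $\{2^{j-1}<\dist(\cdot,E)\le2^j\}$. If $E$ is lacunary and a set $E'$ has boundedly many points in each Whitney interval, then $E\cup E'$ is lacunary. Indeed, $E'$ splits into boundedly many classes within which $|x-x'|\gtrsim\dist(x,E)$, and these can be added one at a time.

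Section \ref{reduction} reduces Theorem \ref{main} to a distributional inequality for $1\le R<2$. Section \ref{cells} contains the covering lemma and uses it to partition the radii, at each point of the plane, into cells of small average oscillation. Section \ref{outline} lists four estimates and deduces the distributional inequality from them. The two harder ones, Estimates \ref{dominant} and \ref{stopped}, are proved in Section \ref{details}.

Implicit constants may depend on $D$, $\lambda$, $\Theta_0$ and on exponents. We write $z=(x,y)$. The maximal operator $M$ and the convolution $*$ act in $x$, and $*_\theta$ denotes convolution along $e_\theta$. Put $\varphi_s(u)=s(1+s|u|)^{-2}$. For $g\ge0$,
\begin{equation}\label{slow}
\varphi_s*g(x)\le(1+s|x-x'|)^2\,\varphi_s*g(x').
\end{equation}
If a function $g$ on the line has spectrum in an interval of length $O(s)$, then a smooth reproducing kernel gives, for $s|u|\le1$,
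\begin{equation}\label{bern}
|g|\lesssim\varphi_s*|g|,\qquad \big||g(x+u)|-|g(x)|\big|\lesssim s|u|\,\varphi_s*|g|(x).
\end{equation}

\section{Reduction to estimates for a single annulus}\label{reduction}

After adding finitely many points of $\Theta$ to every $\Theta_i$, we may assume that $K_{\Theta_0}$ is bounded. Any finite subset of $\Theta$ lies in a finite subset which contains $\Theta_0$ and contains, with each point of $\Theta_i$, a nearest point of $\Theta_{i-1}$. Such a subset is lacunary with the same $D$, $\lambda$ and $\Theta_0$. By Fatou's lemma we may therefore assume that $\Theta$ is finite. Suprema in $R$ may be taken over dyadic rationals.

The theorem is known for $\Theta_0$. It thus suffices to fix $i$, put $\Theta^0=\Theta_{i-1}$ and $\Theta^1=\Theta_i$, and estimate $S_R^{\Theta^0}-S_R^{\Theta^1}$.

Let $d(\phi)=\dist(\phi,\Theta^0)$. Cut the circle at the points of $\Theta^1$, at the midpoints of the gaps of $\Theta^0$ and of $\Theta^1$, and wherever $d$ is a power of two. By \eqref{lac}, each Whitney interval of $\Theta^0$ contains boundedly many cuts. For each of the resulting open arcs $v$ there is a power of two $d_v$ with $d_v/2<d<d_v$ on $v$. For $k=0,1$, one point $\theta_v^k\in\Theta^k$ is nearest to all points of $v$. The arc lies on one side of $\theta_v^k$ and within distance $d_v$ of it.

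Let $f_v$ be the Fourier projection of $f$ to the sector over $v$. In this sector, $RK_{\Theta^k}$ coincides with the half plane $\zeta\cdot e_{\theta_v^k}\le R$. Hence only the finitely many arcs with $\theta_v^0\ne\theta_v^1$ contribute to the difference. Fix a small constant $c_0$. The boundedly many arcs with $d_v>c_0$ are handled by the Carleson--Hunt theorem. After splitting the others into boundedly many families and rotating, it remains to estimate
$$Y_R=\sum_{v\in\cV}Y^v_R,\qquad Y_R^v=(S_R^{\Theta^0}-S_R^{\Theta^1})f_v ,$$
where $\cV$ is a finite family of arcs in $[-2c_0,2c_0]$ with $d_v\le c_0$. We may also assume for each $k$ that the arcs $v\in \cV$ all lie to the left, or all to the right, of their points $\theta_v^k$.

A \emph{side} $\tau$ of \emph{kind} $k$ is the set of all $v\in\cV$ for which $\theta_v^k$ takes a given value $\theta_\tau$. Put $d_\tau=\max_{v\in\tau}d_v$. Let $X_R^{\tau,v}$ be the Fourier projection of $f_v$ to the half plane $\zeta\cdot e_{\theta_\tau}\le R$, and let $X_R^\tau=\sum_{v\in\tau}X_R^{\tau,v}$. Thus $Y_R^v=X_R^{\tau^0,v}-X_R^{\tau^1,v}$, where $\tau^k$ is the side of kind $k$ containing $v$. By the \emph{atoms} of $\tau$ we mean the indices $a=\tau$ and $a=(\tau,v)$ with $v\in\tau$. We set $d_{(\tau,v)}=d_v$.

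For distinct sides of the same kind, the arcs of one of them lie between $\theta_\tau$ and $\theta_{\tau'}$. With \eqref{lac} this gives
\begin{equation}\label{sep}
\min(d_\tau,d_{\tau'})\lesssim|\theta_\tau-\theta_{\tau'}| .
\end{equation}
For $1\le R,R'<2$ we also have
\begin{equation}\label{spec}
\begin{gathered}
\operatorname{spec}Y_R^v\text{ lies within }O(d_v^2)\text{ of }\{Re_\phi:\phi\in v\},\\
\operatorname{spec}(X^{\tau,v}_R-X^{\tau,v}_{R'})\text{ lies within }O(d_v^2+|R-R'|)\text{ of that set}.
\end{gathered}
\end{equation}

Summing over the atoms of all sides, define
$$\cM f=\Big(\sum_a\big(M\sup_{R>0}|X_R^a|\big)^2\Big)^{1/2}.$$

\begin{lemma}\label{majorant}
For $1<p<\infty$ we have $\|\cM f\|_p\lesssim\|f\|_p$.
\end{lemma}

\begin{proof}
We have $\sup_R|X^a_R|\le C_{\theta_\tau}f_a$, where $f_a$ is the projection of $f$ to the sectors of $a$ and $C_\theta$ is the Carleson operator in the direction $e_\theta$. By Theorem \ref{LP} and randomization, $F=(\sum_a|f_a|^2)^{1/2}$ satisfies $\|F\|_p\lesssim\|f\|_p$.

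For $u>0$ and $r>1$ put $\tilde u=(\sup_{\theta\in\Theta}M_\theta u^r)^{1/r}$. On each line parallel to $e_\theta$, the weight $(M_\theta u^r)^{1/r}$ is in $A_1$, with constant depending only on $r$. Apply Theorem \ref{carleson}(b) to this weight and to its reciprocal. For $F^*=(\sum_a|C_{\theta_\tau}f_a|^2)^{1/2}$ we get
$$\int (F^*)^2u\lesssim\int F^2\tilde u,\qquad\int (F^*)^2\tilde u^{-1}\lesssim\int F^2u^{-1}.$$
The map $u\mapsto\tilde u$ is bounded on $L^q$ for $q>r$. If $p>2$, the first inequality and duality give $\|F^*\|_p\lesssim\|F\|_p$. If $p<2$, the same follows from the second inequality, with $u$ decreasing to $F^{2-p}$, and H\"older's inequality. The case $p=2$ is clear. The Fefferman--Stein inequality completes the proof.
\end{proof}

Let $P$ be the Fourier projection to $1/2\le|\zeta|\le4$. We will prove:

\begin{thm}\label{goodlambda}
There is a constant $A_0$ such that for all $N\ge1$, $A\ge A_0$ and $t>0$,
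$$\Big|\Big\{\sup_{1\le R<2}|Y_R|>At,\ \cM f\le t\Big\}\Big|\lesssim_N A^{-N}t^{-2}\|Pf\|_2^2 .$$
\end{thm}

The operator $\cM$ commutes with dyadic dilations. Summing over dyadic ranges of $R$, we obtain the same bound for $Y^*=\sup_{R>0}|Y_R|$, with $\|f\|_2^2$ on the right. If $|f|\le\one_F$, Lemma \ref{majorant} then gives, for any $p_1>1$,
$$|\{Y^*>At\}|\lesssim(t^{-p_1}+A^{-N}t^{-2})|F| .$$
Fix $p$ and $\mu>0$. For $\mu\le1$ take $t=\mu^{1+\beta}$, $A=A_0\mu^{-\beta}$ and $p_1=p/(1+\beta)$, with $\beta>0$ small. For $\mu>1$ take $t=\mu^{1/2}$, $A=A_0\mu^{1/2}$ and $p_1=2p$. With $N$ large, both choices yield $|\{Y^*>A_0\mu\}|\lesssim\mu^{-p}|F|$. This holds for every $1<p<\infty$, so Theorem \ref{main} follows from Theorem \ref{goodlambda} by interpolation.

\section{Construction of the cells}\label{cells}

From now on $t=1$ and $\m=\|Pf\|_2^2$. It suffices to consider radii in $[1,2)\cap2^{-J}\mathbb Z$, where $J$ is so large that $2^{-J}<d_v^2$ for all $v\in \cV$, and to prove bounds independent of $J$. An \emph{interval of radii} $B$ is a set of consecutive radii. The letters $\Omega$ and $\omega$ denote dyadic intervals of radii, and $|\Omega|=2^{-J}\#\Omega$. The halves of $\omega$ are $\omega^\pm$, and the \emph{root} is the set of all radii. Let $s(\Omega)$ be the least power of two that is at least $|\Omega|^{1/2}$.

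\subsection{A covering lemma}

Let $\sigma(\Omega)$ be a power of two that is a nondecreasing function of $|\Omega|$. A \emph{tile} is a pair $(I,\Omega)$, where $I\subset\R$ is dyadic and $|I|=1/\sigma(\Omega)$. Suppose we are given $\delta>0$ and, for each $\omega$, an integrable function $w_\omega\ge0$ on $\R$.

We go through the tiles in order of increasing $|\Omega|$. Let $\cA(I,\Omega)$ be the set of those $\omega\subset\Omega$ that are not contained in any $\Omega'\subsetneq\Omega$ belonging to a selected tile $(I',\Omega')$ with $I'\supset I$. We \emph{select} $(I,\Omega)$ if
\begin{equation}\label{rule}
\varphi_{\sigma(\Omega)}*\sum_{\omega\in\cA(I,\Omega)}w_\omega>\delta\quad\text{at the center of }I.
\end{equation}
In that case we say that $\Omega$ is selected at every $x\in I$.

\begin{lemma}\label{cover}
The selected tiles satisfy $\sum|I|\lesssim\delta^{-1}\sum_\omega\|w_\omega\|_1$.
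\end{lemma}

\begin{proof}
By \eqref{rule}, each selected tile has an index $k\ge0$ with
$$\int_{2^kI}\sum_{\omega\in\cA(I,\Omega)}w_\omega\gtrsim2^{3k/2}\delta|I| .$$
Fix $k$ and go through the tiles with this index in order of increasing $|\Omega|$. Keep a tile unless its set $2^kI\times\cA(I,\Omega)$ meets the corresponding set of a tile kept earlier. The kept tiles satisfy
$$\sum2^k|I|\lesssim2^{-k/2}\delta^{-1}\sum_\omega\|w_\omega\|_1 .$$

Suppose $(I',\Omega')$ is discarded on account of $(I,\Omega)$. Then $I'\subset3\cdot2^kI$. Moreover $\cA(I',\Omega')$ contains a subinterval of $\Omega$, and $\Omega\subset\Omega'$, so it contains $\Omega$ itself. But the sets $\cA$ of the tiles selected at a given point are pairwise disjoint. Hence the intervals $I'$ discarded on account of $(I,\Omega)$ are disjoint, and their total length is at most $3\cdot 2^k|I|$. Now sum over $k$.
\end{proof}

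Call $W(x,B)\ge0$ \emph{superadditive} if it vanishes on single radii and $\sum_jW(x,B_j)\le W(x,B)$ for disjoint $B_j\subset B$. Its \emph{increments} are $W(\omega)-W(\omega^-)-W(\omega^+)$, taken to be zero when $\omega$ is a single radius. They add up to the value of $W$ at the root.

Suppose the $w_\omega$ dominate these increments, and $B\subset\Omega$ meets no $\Omega'\subset\Omega$ selected at $x$. Then $\Omega$ is not selected at $x$. By telescoping, $W(\cdot,B)\le\sum_{\omega\in\cA(I,\Omega)}w_\omega$ for the tile with $x\in I$. So \eqref{slow} gives
\begin{equation}\label{light}
\varphi_{\sigma(\Omega)}*W(\cdot,B)(x)\le4\delta .
\end{equation}

\subsection{The cells}

With sums over the atoms $a$ of $\tau$, define
\begin{align*}
O_\tau(z,B)^2&=\sum_a\Big(\varphi_{d_a}*\max_{R,R'\in B}|X^a_R-X^a_{R'}|\Big)^2(z),\\
V_\tau^2&=\sum_a\big(\varphi_{d_a}*\Var X_R^a\big)^2,\qquad U_\tau=\big(M_{\theta_\tau}V_\tau^{3/2}\big)^{2/3},
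\end{align*}
where the variation is over our finite set of radii. Let $O^2$, $V^2$ and $U^2$ be the sums of $O_\tau^2$, $V_\tau^2$ and $U_\tau^2$ over the sides of both kinds. Then $O_\tau\le V_\tau\le U_\tau$. Theorem \ref{carleson}(a), applied on lines parallel to $e_{\theta_\tau}$, and the orthogonality of the sectors give
\begin{equation}\label{U}
\|U\|_2^2\lesssim\m .
\end{equation}

Let $W(z,B)$ be the maximum of $\sum_jO(z,B_j)^3$ over disjoint $B_j\subset B$, and define $W_\tau$ in the same way from $O_\tau$. These functions are superadditive. By Minkowski's inequality, $W\le V^3$ and $W_\tau\le V_\tau^3$. Let $w_\omega$ be the increment of $W/V$ (read as $0$ where $V=0$) plus
$$\sum_{v:\ d_v^2=|\omega|}\Big(\varphi_{d_v}*\max_{R\in\omega}|Y_R^v|\Big)^2 .$$
By \eqref{spec}, the term indexed by $v$ and $\omega$ depends only on the part of $\widehat{f_v}$ at distance $O(d_v^2)$ from the annulus with radii in $\omega$. These frequency regions have bounded overlap. Carleson's theorem and \eqref{U} therefore give $\sum_\omega\|w_\omega\|_{L^1(\R^2)}\lesssim\m$.

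Put $\eps_l=2^{-l}$, and consider levels $l\ge l_0$, with $l_0$ a large integer chosen later. For each $l$, run the selection on every horizontal line with these $w_\omega$, with $\sigma=s$ and with $\delta=\eps_l^{60}$. Let $\cS_l(z)$ be the set of intervals selected at $z$ at some level between $l_0$ and $l$. Lemma \ref{cover} gives
\begin{equation}\label{count}
\int\#\cS_l(z)\,dz\lesssim\eps_l^{-60}\m .
\end{equation}
Single radii are never selected, since their $w_\omega$ vanish.

Cut the radii at the two ends and at the midpoint of each member of $\cS_l(z)$. The resulting intervals are the \emph{cells} of level $l$ at $z$. There are at most $1+3\#\cS_l(z)$ of them. The \emph{top} of a cell $B$ is the half containing $B$ of the smallest member of $\cS_l(z)$ that contains $B$. If there is no such member, the top is the root.

A cell meets no member of $\cS_l(z)$ contained in its top. Each cell of level $l+1$ lies in a cell of level $l$, and their tops are nested in the same order. Finally, suppose that the top $\Omega$ of a cell of level $l$ at $(x,y)$ is not the root, and let $\widehat\Omega$ be its parent. The \emph{base} of the cell is the dyadic interval $I\ni x$ of length $1/s(\widehat\Omega)$. Whether a subinterval of $\widehat\Omega$ is selected does not change as $x$ moves in $I$. So the cell, its top and its subdivision into cells of level $l+1$ are the same throughout the base.

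\section{Outline of the proof of Theorem \ref{goodlambda}}\label{outline}

We use four estimates. In the first three, $B$ is a cell of level $l$ at $z$, its top is $\Omega$, and $\eps=\eps_l$. Let
$$Z_l=\{U^2+M(U^2)>\eps^{-1}\}.$$
By \eqref{U} we have $|Z_l|\lesssim\eps\m$.

\begin{estimate}[Average oscillation]\label{average}
For all $z$ and all $R\in B$,
\begin{equation}\label{unres}
\sum_{v:\ d_v^2\le|\Omega|}\big(\varphi_{d_v}*|Y_R^v|\big)^2(z)\lesssim\eps^{60}.
\end{equation}
If $z\notin Z_l$ and $\Omega'\subset\Omega$ meets $B$, then
\begin{equation}\label{avosc}
\varphi_{s(\Omega')}*O(\cdot,B\cap\Omega')^2(z)\lesssim\eps^{39}.
\end{equation}
\end{estimate}

\begin{proof}
The interval $\Omega$ is not selected at $z$, and all $\omega$ with $R\in\omega\subset\Omega$ belong to the set $\cA$ in \eqref{rule}. The terms in \eqref{unres} have $d_v\le s(\Omega)$. By \eqref{slow}, each is bounded by a constant times its average against $\varphi_{s(\Omega)}$. This proves \eqref{unres}.

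Next, $O^2\le(W/V)^{2/3}V^{2/3}$. H\"older's inequality and \eqref{light} bound the left side of \eqref{avosc} by a constant times $\eps^{40}M(V^2)(z)^{1/3}$, which is at most $\eps^{39}$.
\end{proof}

\begin{estimate}[Caps]\label{cap}
If $z\notin Z_l$, $d_\tau^2>|\Omega|$ and $R,R'\in B$, then
$$\Big|\sum_{v\in\tau:\ d_v^2\le|\Omega|}(X_R^{\tau,v}-X_{R'}^{\tau,v})(z)\Big|\lesssim\eps .$$
\end{estimate}

\begin{proof}
Put $s=s(\Omega)$ and $\theta=\theta_\tau$. We may assume that the sum is not empty, so that $d(\theta)\le2s$. A frequency with angle $\phi$ and with $\zeta\cdot e_\theta$ between $R$ and $R'$ has first coordinate
$$R\sin\theta+R\cos\theta\tan(\phi-\theta)+O(|\Omega|).$$
Hence the sum is reproduced by a smooth horizontal projection $\Pi$ to an $O(s)$ neighborhood of $R\sin\theta$, with kernel $O(\varphi_s)$.

Write the sum as $X^\tau_R-X^\tau_{R'}$ minus the terms with $d_v^2>|\Omega|$, and apply $\Pi$. Of these terms, only those with $v$ at distance $O(s)$ from $\theta$ survive. They have $d_v\sim s$, so there are boundedly many. Since $\varphi_s\lesssim\varphi_s*\varphi_{d}$ for $d\ge s$, the sum is $O(\varphi_s*O_\tau(\cdot,B))$. Now apply Cauchy--Schwarz and \eqref{avosc}.
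\end{proof}

The remaining two estimates are proved in Section \ref{details}.

\begin{estimate}[Dominant side]\label{dominant}
There is a set $Z_l'\supset Z_l$ with $|Z_l'|\lesssim\eps\m$ such that the following holds for $z\notin Z_l'$. For every cell $B$ and each of the two kinds, there is a side $\tau^*$ of that kind with
$$\sum_{\tau\ne\tau^*}O_\tau(z,B)^2\lesssim\eps^4,$$
the sum being over the other sides of that kind.
\end{estimate}

\begin{estimate}[Stopped sums]\label{stopped}
Let $I\subset\R$ be dyadic, $1\le R\le2$, $\mu>0$ and $2<q<\infty$. For a family of arcs $v\in\cV$ with $d_v\ge1/|I|$, let $F_v\in L^2(\R)$ have spectrum within $O(d_v^2)$ of $R\sin v$. Put $\sigma_v=\varphi_{d_v}*|F_v|$.

{\rm(a)} For each power of two $d\ge1/|I|$, let $E_d\subset I$ be a union of dyadic intervals of length $1/d$. Assume that $E_{2d}\subset E_d$ and that $\sum_{d_v\le d}\sigma_v^2\le\mu^2$ on $E_d$. Then
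$$\Big\|\sum_v\one_{E_{d_v}}F_v\Big\|_q\lesssim\mu|I|^{1/q}.$$

{\rm(b)} There is a function $G$ with $\|G\|_q\lesssim\mu|I|^{1/q}$ that equals $\sum_vF_v$ at every point of $I$ where $\sum_v\sigma_v^2\le\mu^2$.
\end{estimate}

We now prove Theorem \ref{goodlambda}. Choose $l_0$ so that $\eps_{l_0}\sim A^{-N}$, and let $q=61N$. Given $z$ and a radius $R$, let $B_l$ be the cell of level $l$ containing $R$, let $\Omega_l$ be its top, and put
$$R_l=\min B_l,\qquad\cV_l=\{v\in\cV:d_v^2>|\Omega_l|\},\qquad\Phi_l=\sum_{v\in\cV_l}Y^v_{R_l}(z).$$
If $\Omega_l$ is the root, then $\cV_l$ is empty. Otherwise every $v\in\cV_l$ has $d_v\ge1/|I|$, where $I$ is the base of $B_l$.

Suppose $z$ lies in no $Z_l$. By Estimate \ref{average}, \eqref{slow} and \eqref{bern}, each of the finitely many terms of $Y_R(z)-\Phi_l$ tends to zero as $l\to\infty$. The rate may depend on $J$, which does not matter. Thus it suffices to bound $\Phi_l$ uniformly in $l$. We have
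$$\Phi_{l+1}-\Phi_l=\Psi_l+\Delta_l^0-\Delta_l^1,$$
where
$$\Psi_l=\sum_{v\in\cV_{l+1}\setminus\cV_l}Y^v_{R_{l+1}},\qquad
\Delta^k_l=\sum_{\tau\text{ of kind }k}\ \sum_{v\in\tau\cap\cV_l}\big(X^{\tau,v}_{R_{l+1}}-X^{\tau,v}_{R_l}\big).$$

We will apply Estimate \ref{stopped} on the bases of cells, on each horizontal line. Its spectral hypothesis holds by \eqref{spec}. Consider either the cells of level $l$, or the nested pairs of cells of levels $l$ and $l+1$, with the base of the larger one. In both cases, by \eqref{count}, the total length of the bases, integrated in $y$, is $O(\eps_l^{-60}\m)$. So an exceptional subset of relative measure $\eta$ in every base costs $O(\eta\eps_l^{-60}\m)$ in all, and serves for all radii $R$ at once.

\subsection{The terms $\Phi_{l_0}$ and $\Psi_l$}

Where $\cM f\le1$ we have $\sum_v(\varphi_{d_v}*|Y^v_{R_{l_0}}|)^2\lesssim1$. By Estimate \ref{stopped}(b) and Chebyshev's inequality, $|\Phi_{l_0}|\le A/2$ there, outside a set of measure
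$$O(A^{-q}\eps_{l_0}^{-60}\m)=O(A^{-N}\m).$$

For $\Psi_l$, fix a cell $B_{l+1}$ with base $I$, and put $F_v=Y^v_{R_{l+1}}$ for $v\in\cV_{l+1}$. The top $\Omega_l$ may vary with $x\in I$. Let $E_d=\{x\in I:d^2\le|\Omega_l|\}$. For $d\le1$, membership in $E_d$ means that no dyadic interval of length at most $d^2$ containing $R_{l+1}$ belongs to $\cS_l$. So $E_d$ is a union of dyadic intervals of length $1/d$. We have $\Psi_l=\sum_v\one_{E_{d_v}}F_v$, and by \eqref{unres} the hypothesis of Estimate \ref{stopped}(a) holds with $\mu\sim\eps_l^{30}$. Hence $|\Psi_l|\le\eps_l$ outside a set of measure $O(\eps_l\m)$.

\subsection{The terms $\Delta_l^k$}

Fix the kind $k$ and a pair $B_{l+1}\subset B_l$, and let $I$ be the base of $B_l$. Let $D_\tau$ be the inner sum in $\Delta_l^k$. Choose a random set $\cE$ of sides of kind $k$, each included independently with probability $1/2$. Apply Estimate \ref{stopped}(b) to the terms of $\sum_{\tau\in\cE}D_\tau$, with $\mu$ a large multiple of $\eps_l^2$, and call the resulting function $G_\cE$.

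For $z\notin Z_l'$ let $\tau_l$ be the dominant side of $B_l$ from Estimate \ref{dominant}. If $\tau_l\notin\cE$, then $G_\cE=\sum_{\tau\in\cE}D_\tau$ at $z$. Therefore
$$\Big|\sum_{\tau\ne\tau_l}D_\tau\Big|=4\Big|\mathbb E\,\one_{\tau_l\notin\cE}\sum_{\tau\in\cE}D_\tau\Big|\le4\,\mathbb E|G_\cE| .$$
The right side has $L^q(I)$ norm $O(\eps_l^2|I|^{1/q})$. It is thus $O(\eps_l)$ outside a set of relative measure $O(\eps_l^q)$. With Estimate \ref{cap} we conclude that, outside a set of measure $O(\eps_l\m)$,
\begin{equation}\label{link}
\Delta_l^k=\one_{\{d_{\tau_l}^2>|\Omega_l|\}}\big(X^{\tau_l}_{R_{l+1}}-X^{\tau_l}_{R_l}\big)+O(\eps_l).
\end{equation}

Now let $z$ satisfy $\cM f(z)\le1$ and avoid the exceptional sets of all levels. Divide any finite initial range of levels into maximal runs on which $\tau_l$ equals a fixed side $\tau$. Within a run, the indicator in \eqref{link} is nondecreasing in $l$. So the main terms telescope, either to zero or to a single difference $X^\tau_{R'}-X^\tau_{R''}$. Here $R',R''\in B_j$ for a level $j$ of the run with $d_\tau^2>|\Omega_j|$. By \eqref{spec} and \eqref{bern}, this difference is $O(O_\tau(z,B_j))$.

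For the first run, $O_\tau(z,B_j)\lesssim\cM f(z)\le1$. If a later run starts at level $l$, then $\tau\ne\tau_{l-1}$, and Estimate \ref{dominant} gives
$$O_\tau(z,B_j)\le O_\tau(z,B_{l-1})\lesssim\eps_{l-1}^2 .$$
Hence the partial sums of $\sum_l\Delta_l^k$ are bounded by a constant.

Altogether, $|Y_R(z)|\le A/2+O(1)$ for all radii $R$. This is at most $A$ if $A_0$ is large. The excluded sets have total measure $O(A^{-N}\m)$, and Theorem \ref{goodlambda} follows.

\section{Proof of Estimates \ref{dominant} and \ref{stopped}}\label{details}

\subsection{Proof of Estimate \ref{dominant}}

Fix the level and the kind, and put $\kappa=\eps^{18}$ and $\alpha=\eps^5$. We may assume that $\eps$ is small, since $A\ge A_0$. We write $\theta,\theta'$ for $\theta_\tau,\theta_{\tau'}$.

Let $B\subset\Omega$ be any interval of radii. For $R,R'\in B$ and an atom $a$ of $\tau$, the restriction of $X^a_R-X^a_{R'}$ to a line parallel to $e_\theta$ has spectrum in an interval of length $|\Omega|$. Apply \eqref{bern} on these lines, convolve horizontally, and use Minkowski's inequality. For $|u||\Omega|\le1$ we obtain
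\begin{align}
O_\tau(z,B)&\lesssim\varphi_{|\Omega|}*_\theta O_\tau(\cdot,B)(z),\label{repro}\\
O_\tau(z+ue_\theta,B)&\le O_\tau(z,B)+C|u||\Omega|\,U_\tau(z).\label{invar}
\end{align}

Let $T(\tau)$ consist of $1$ and the nonzero numbers among $\dist(\theta,\Theta_j)$, $0\le j\le D$. We claim that any two distinct sides can be named $\tau,\tau'$ in such a way that
\begin{equation}\label{pairs}
|\theta-\theta'|\sim t\quad\text{for some }t\in T(\tau).
\end{equation}
Indeed, let $j$ be the least index for which both angles are within $|\theta-\theta'|/4$ of $\Theta_j$. Then $\Theta_j$ has two points at a distance comparable to $|\theta-\theta'|$. If $j=0$, this distance is comparable to $1$. Otherwise \eqref{lac} shows that both angles are within $O(|\theta-\theta'|)$ of $\Theta_{j-1}$, while one of them is farther than $|\theta-\theta'|/4$ from it.

Fix $\tau$ and $t\in T(\tau)$. Let
$$h(z,B)=\sum_{\tau':\ |\theta-\theta'|\sim t}O_{\tau'}(z,B)^2,$$
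with the constants of \eqref{pairs}. Call $\Omega$ \emph{short} if $s(\Omega)\le C\kappa t$, for a large constant $C$. Parametrize the lines parallel to $e_\theta$ by $z\cdot e_\theta$. For short $\Omega$, let $L(z,\Omega)$ be the dyadic segment of such a line which contains $z$ and whose length is the largest power of two not exceeding $1/(ts(\Omega))$. This length is $O(\kappa/|\Omega|)$, and so is less than $1/|\Omega|$.

Suppose that $z\notin Z_l$, that $B$ is a cell at $z$, and that $\Omega'$ is a short subinterval of its top which meets $B$. For each $\tau'$ occurring in $h$ we can write
$$ue_\theta=(u',0)+u''e_{\theta'},\qquad u'=u\,\frac{\sin(\theta-\theta')}{\cos\theta'},\qquad|u''|\sim|u| .$$
As $z+ue_\theta$ runs through $L(z,\Omega')$, the number $u'$ runs through an interval containing $0$ of length comparable to $1/s(\Omega')$, and $|u''||\Omega'|\lesssim\kappa$. Apply \eqref{invar} to $\tau'$ at the point $z+(u',0)$, square, average, and sum over $\tau'$. This bounds the average of $h(\cdot,B\cap\Omega')$ over $L(z,\Omega')$ by a constant times
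$$\varphi_{s(\Omega')}*O(\cdot,B\cap\Omega')^2(z)+\kappa^2\varphi_{s(\Omega')}*U^2(z).$$
By \eqref{avosc} and the definition of $Z_l$, we get
\begin{equation}\label{lineav}
\frac1{|L(z,\Omega')|}\int_{L(z,\Omega')}h(\cdot,B\cap\Omega')\le\gamma,\qquad\gamma=C'\eps^{35}.
\end{equation}

Call an interval of radii $B$ \emph{admissible} at $z$ if the following three conditions hold:
\begin{itemize}
\item $O_\tau(z,B)>\alpha U_\tau(z)$;
\item the smallest dyadic interval $\Omega\supset B$ is short;
\item \eqref{lineav} holds for every $\Omega'\subset\Omega$ that meets $B$.
\end{itemize}
Let $h^*_{\tau,t}(z)$ be the maximum of $h(z,B)$ over admissible $B$, or zero if there is none.

\begin{lemma}\label{line}
We have $\int U_\tau^2\,h^*_{\tau,t}\lesssim\gamma\alpha^{-5}\int V_\tau^2$.
\end{lemma}

Assume the lemma for the moment. The function $H=\sum_\tau\sum_{t\in T(\tau)}U_\tau^2h^*_{\tau,t}$ then has integral $O(\eps^{10}\m)$. We put $Z_l'=Z_l\cup\{H>\eps^8\}$.

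Let $z\notin Z_l'$, let $B$ be a cell at $z$ with top $\Omega$, and let $s=s(\Omega)$. Call a side \emph{long} if $d_\tau>s/\kappa$. For the other sides, \eqref{slow} gives $O_\tau(z,B)^2\lesssim\kappa^{-1}\varphi_s*O_\tau(\cdot,B)^2(z)$. By \eqref{avosc}, their total contribution is $O(\eps^{21})$.

For two long sides related by \eqref{pairs}, inequality \eqref{sep} shows that $\Omega$ is short for that $t$. Then either $O_\tau(z,B)\le\alpha U_\tau(z)$ or $B$ is admissible. Hence
$$\sum_{\tau\ne\tau'\text{ long}}O_\tau(z,B)^2O_{\tau'}(z,B)^2\lesssim\alpha^2U(z)^4+H(z)\lesssim\eps^8 .$$
Let $\tau^*$ be a long side with the largest $O_\tau(z,B)$, or any side if none is long. The left side of the last display is at least the square of the sum of $O_\tau(z,B)^2$ over the long sides $\tau\ne\tau^*$. This proves Estimate \ref{dominant}.

\begin{proof}[Proof of Lemma \ref{line}]
Fix an integer $n$ and a line parallel to $e_\theta$. Let $\Lambda=C_1\alpha^{-2}2^n$, with $C_1$ large. On this line run the selection of Section \ref{cells} with $\sigma(\Omega)=|\Omega|$, with the increments of $W_\tau\one_{V_\tau\le\Lambda}$, and with $\delta=c(\alpha2^n)^3$ for a small $c>0$. By Lemma \ref{cover}, the selected tiles $(I_0,\Omega_0)$ satisfy
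\begin{equation}\label{linecount}
\sum|I_0|\lesssim(\alpha2^n)^{-3}\int_{V_\tau\le\Lambda}V_\tau^3 ,
\end{equation}
the integral being over the line. Mark three radii in each $\Omega_0$: the first, the last, and the last of its left half.

Let $z$ be a point of the line with $2^n\le U_\tau(z)<2^{n+1}$. Let $B$ be admissible at $z$, and let $\Omega$ be the smallest dyadic interval containing it. By \eqref{repro}, $\varphi_{|\Omega|}*_\theta O_\tau(\cdot,B)(z)\gtrsim\alpha2^n$. The set $\{V_\tau>\Lambda\}$ contributes only $O(\Lambda^{-1/2}U_\tau(z)^{3/2})=O(C_1^{-1/2}\alpha2^n)$ to this average. By Jensen's inequality, \eqref{light} fails for $W_\tau\one_{V_\tau\le\Lambda}$ if $c$ is small.

So $B$ meets some $\Omega_0\subset\Omega$ that is selected at $z$. Then $B$ contains a marked radius $R^*$ of $\Omega_0$. This is clear if $B\not\subset\Omega_0$. Otherwise $\Omega_0=\Omega$, and $B$ meets both halves of it. With $B^+=B\cap[R^*,\infty)$ and $B^-=B\cap(-\infty,R^*]$ we have
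$$h(z,B)\le2h(z,B^+)+2h(z,B^-).$$

Now fix the tile $(I_0,\Omega_0)$, with $\Omega_0$ short, and the marked radius $R^*$. We will find intervals $B^*(z)$, $z\in I_0$, which contain every $B^+$ arising in this way and satisfy
\begin{equation}\label{stop}
\int_{I_0}h(z,B^*(z))\le2\gamma|I_0| .
\end{equation}
Let $\Omega_0\subset\Omega_1\subset\cdots$ be the short ancestors of $\Omega_0$, and put $\Omega_j^+=\Omega_j\cap[R^*,\infty)$. The segments $L_j=L(z,\Omega_j)$ are contained in $I_0$. They decrease with $j$, by a factor of at most two at each step.

Let $j=j(z)$ be the first index for which the average of $h(\cdot,\Omega_j^+)$ over $L_j$ exceeds $\gamma$, or the last index if there is none. Let $B^*(z)\subset\Omega_j^+$ be the longest interval starting at $R^*$ for which $h(\cdot,B^*(z))$ has average at most $2\gamma$ over $L_j$. The segments $L_{j(z)}$ partition $I_0$, and $B^*$ is constant on each of them. This gives \eqref{stop}.

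To see that $B^+\subset B^*(z)$, write $\Omega=\Omega_k$. If $k<j$, then $B^+\subset\Omega_{j-1}^+$. The function $h(\cdot,\Omega_{j-1}^+)$ has average at most $\gamma$ over $L_{j-1}$, hence at most $2\gamma$ over $L_j$. If $k\ge j$, then by admissibility $h(\cdot,B^+\cap\Omega_j)$ has average at most $\gamma$ over $L_j$. When $k=j$ we have $B^+\subset\Omega_j$. When $k>j$, the choice of $j$ forces $B^+\cap\Omega_j\ne\Omega_j^+$, and again $B^+\subset\Omega_j$. In all cases $B^+\subset B^*(z)$.

The intervals $B^-$ are treated symmetrically. Sum \eqref{stop} over tiles and marked radii, use \eqref{linecount}, and integrate over all parallel lines. We obtain
$$\int U_\tau^2h^*_{\tau,t}\lesssim\sum_n4^n\gamma(\alpha2^n)^{-3}\int_{V_\tau\le C_1\alpha^{-2}2^n}V_\tau^3\lesssim\gamma\alpha^{-5}\int V_\tau^2 .\qedhere$$
\end{proof}

\subsection{Proof of Estimate \ref{stopped}}

We may assume $\mu=1$. Part (b) follows from (a). To see this, let $E_d$ be the union of the dyadic subintervals of $I$ of length $1/d$ that contain a point where $\sum_{d_v\le d}\sigma_v^2\le1$. By \eqref{slow}, this sum is $O(1)$ on $E_d$, and we take $G=\sum_v\one_{E_{d_v}}F_v$.

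For (a), let $E$ be the image under $\phi\mapsto R\sin\phi$ of $(\Theta^0\cap[-1,1])\cup\{-1,1\}$. This is a lacunary set. For a small constant $c_1$, let $J_v$ be the $c_1d_v$ neighborhood of $R\sin v$. Then $|J_v|\sim\dist(J_v,E)\sim d_v$, and each Whitney interval of $E$ meets boundedly many $J_v$. So $E$ remains lacunary when the endpoints of the $J_v$ are added. Each $J_v$ consists of boundedly many complementary intervals of the enlarged set, and each of those lies in boundedly many $J_v$. Theorem \ref{LP} and the vector-valued bound for the Hilbert transform give
\begin{equation}\label{reverse}
\Big\|\sum_vG_v\Big\|_r\lesssim\Big\|\Big(\sum_v|G_v|^2\Big)^{1/2}\Big\|_r,\qquad1<r<\infty,
\end{equation}
whenever each $G_v$ has spectrum in $J_v$.

Choose a Schwartz function $\psi\ge0$ with integral one, positive on $[-1,1]$, and with spectrum in $[-c_1/2,c_1/2]$. Since $c_0$ is small, \eqref{reverse} applies to $F_v$ multiplied by any function with spectrum in $[-c_1d_v/2,c_1d_v/2]$. For $1/|I|\le d\le c_0$ with $E_d$ nonempty, put
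$$\chi_d=d\,\psi(d\,\cdot)*\one_{E_d},\qquad H_d=\sum_{d_v=d}F_v,\qquad g_d=\Big(\sum_{d_v=d}|F_v|^2\Big)^{1/2}.$$
By \eqref{slow} and \eqref{bern},
$$g_d(x)\lesssim(1+d\dist(x,E_d))^2,\qquad\sum_d\one_{E_d}g_d^2\lesssim\one_I .$$
Let $Q$ be an interval of length $1/d$ and center $x_Q$. Applying \eqref{reverse} to the functions $\psi(d(x-x_Q))F_v$ with $d_v=d$, we get
\begin{equation}\label{local}
\|H_d\|_{L^r(Q)}\lesssim|Q|^{1/r}(1+d\dist(Q,E_d))^2,\qquad1<r<\infty .
\end{equation}

Let $\mathcal Q_d$ be the set of dyadic intervals $Q\subset E_d$ of length $1/d$ that are adjacent to the complement of $E_d$. Put $u_Q(x)=(1+\dist(x,Q)/|Q|)^{-10}$ and
$$\Gamma=\sum_d\sum_{Q\in\mathcal Q_d}u_Q\,(1+|H_d|).$$
The difference $\one_{E_d}-\chi_d$ decays rapidly at scale $1/d$ away from the boundary of $E_d$. Therefore
$$\Big|\sum_d(\one_{E_d}-\chi_d)H_d\Big|\lesssim\Gamma,\qquad\sum_d\chi_d^2g_d^2\lesssim\one_I+\Gamma .$$
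By \eqref{reverse} for the functions $\chi_{d_v}F_v$, it now suffices to prove
\begin{equation}\label{gamma}
\|\Gamma\|_r\lesssim|I|^{1/r}\quad\text{for }r=q\text{ and }r=q/2 .
\end{equation}

Let $g\ge0$ with $\|g\|_{r'}=1$, and put $\tilde g=(Mg^\rho)^{1/\rho}$ for some $1<\rho<r'$. H\"older's inequality and \eqref{local} give
$$\int\Gamma g\lesssim\sum_d\sum_{Q\in\mathcal Q_d}|Q|\inf_{3Q}\tilde g .$$
Call a dyadic interval of length $1/d$ \emph{removed} if it lies in $E_{d/2}\setminus E_d$, where $E_{1/(2|I|)}$ means $I$. Call the two neighbors of $I$ of length $|I|$ removed as well. The removed intervals are disjoint and lie in $3I$.

Each $Q\in\mathcal Q_d$ has a neighbor of the same length outside $E_d$. This neighbor is an end piece of a removed interval, of relative length $2^{-m}$ for some $m\ge0$. For fixed $m$, these end pieces form a set $P_m$ of measure at most $6\cdot2^{-m}|I|$, and each is used at most twice. Hence
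$$\int\Gamma g\lesssim\sum_{m\ge0}\int_{P_m}\tilde g\lesssim\sum_{m\ge0}(2^{-m}|I|)^{1/r}\lesssim|I|^{1/r}.$$
This proves \eqref{gamma} and Estimate \ref{stopped}, and completes the proof of Theorem \ref{main}.

\end{document}
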